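# Finite-time blow-up for the unforced two-dimensional inhomogeneous Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that classical solutions of the two-dimensional incompressible Euler equations with variable density can blow up in finite time without any external force. This happens in every smooth, bounded, simply connected domain. The initial velocity can be smooth, and the initial density can be positive, of class $C^{1,\alpha}$, and smooth except at one boundary point. No symmetry is assumed. We determine the blow-up rates and show that the blow-up is stable in $C^{1,\alpha}$, subject to two linear conditions.

## 1. Introduction

Let $D\subset\mathbb R^2$ be a bounded, simply connected domain with smooth boundary. Let $\nu$ be its inward unit normal and $\kappa$ its curvature, positive for a disc. The inhomogeneous Euler equations are

$$
\partial_t\rho+u\cdot\nabla\rho=0,\qquad \rho(\partial_tu+u\cdot\nabla u)+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u\cdot\nu|_{\partial D}=0. \tag{1}
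$$

Data are *admissible* if the density is positive on $\overline D$ and the velocity is divergence-free and tangent to $\partial D$.

### Previous results

Local well-posedness goes back to Marsden [17] and Beirão da Veiga–Valli [3]. For constant density, classical solutions are global. Whether this remains true for variable density has been open. Long lifespans are known for nearly constant density [2, 10], and global solutions are known in special classes; see [19] and the references in [9].

To my knowledge, the only previous blow-up result is that of Córdoba, Laín-Sanclemente and Martínez-Zoroa [9]. It concerns the *forced* system on $\mathbb R^2$. It has sources in both the mass and momentum equations, bounded in $C^{1,\alpha}$ for $\alpha<\sqrt{4/3}-1$. The singularity is "screened": the part of the force that cannot be absorbed into the pressure itself becomes singular. The authors ask whether an unscreened singularity exists [9, §1.5].

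Unforced blow-up is known for the Boussinesq system [7, 8, 13] and for the three-dimensional Euler equations, including from smooth data [1, 4, 8, 11, 18]. These results do not cover (1), which has neither gravity nor vortex stretching.

### Main result

**Theorem 1.** *Let $(\bar\rho,\bar u)\in C^\infty(\overline D)$ be admissible, let $\varepsilon>0$, and let $x_0\in\partial D$ satisfy*

$$\kappa(x_0)>0,\qquad \bar u(x_0)\ne0,\qquad \nabla\bar\rho(x_0)=0 .$$

*There exist $\alpha_0,\delta>0$ with the following property. Let $0<\alpha\le\alpha_0$, and take any admissible data*

$$
\rho_0=\bar\rho+\varepsilon|x-x_0|^{1+\alpha}+\rho',\qquad u_0=\bar u+u',
$$

*where $\|\rho'\|_{C^{1,\alpha}}\le\delta$, $\nabla\rho'(x_0)=0$ and $\|u'\|_{C^{1,\alpha}}\le\alpha$. Then the unique $C^{1,\alpha}$ solution of (1) has finite lifespan $T\asymp\sqrt\alpha$. For $t$ close to $T$,*

$$
\|\operatorname{curl}u(t)\|_{L^\infty}\asymp\frac{\alpha}{T-t},\qquad \|\nabla\rho(t)\|_{L^\infty}\asymp\frac{\alpha}{(T-t)^2}.
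$$

*There is a point $z_*\in\partial D$ such that $(\rho,u)$ stays bounded in $C^{1,\alpha}$ outside every neighbourhood of $z_*$. The constants in $\asymp$ depend only on $D,\bar\rho,\bar u,x_0,\varepsilon$.*

For example, in the unit disc the data

$$u_0=(-x_2,x_1),\qquad \rho_0=1+|x-(1,0)|^{1+\alpha}$$

blow up for all small $\alpha$. The hypotheses can be met in every $D$. Take a point of positive curvature, $\bar\rho=1$, and the flow with vorticity $1$, which does not vanish on $\partial D$ by Hopf's lemma.

Thus global regularity fails for (1) in a class in which the problem is locally well posed. When $\rho'=u'=0$, the data also lie in $H^s$ for $2<s<2+\alpha$, so it fails in those spaces too. Since there is no force, the theorem answers the bounded-domain version of the question in [9]. It does not treat $C^\infty$ data or domains without boundary.

### Method

The starting point is an idea of J. Chen [6]. In $C^{1,\alpha}$ blow-up, only the roughness at the singular point matters. One-point roughness can then be tracked by Hölder norms whose weights vanish at that point. In [6] the point is fixed by symmetry, and the weighted estimates are applied to a blow-up that is already known.

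Here we attach the point to a moving boundary particle, whose centripetal acceleration plays the role of gravity. We make the weighted estimates uniform up to the blow-up time. Together with a Riccati inequality in the scale variable, they replace the self-similar profile and its stability analysis. Smoothness away from the point lets us estimate the errors caused by the pressure with a fixed Hölder exponent. These errors therefore avoid the factor $1/\alpha$ in Schauder's estimate.

Several other ideas are borrowed. The boundary scenario is that of Luo–Hou [16] and Chen–Hou [7]. The leading term of the Biot–Savart law comes from Kiselev–Šverák [15], and the use of $\alpha$ as a small parameter from Elgindi [11]. Scale-invariant Hölder norms appear in Elgindi–Jeong [12]. Subtracting a shear in Lemma 3 is a simple form of Chemin's striated regularity [5]. The local comparison of (1) with the Boussinesq system is used in [9], where it is arranged by the force.

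## 2. Local theory

Write $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\omega=\nabla^\perp\cdot u$. Then $u=K\omega$, where $K=\nabla^\perp\Delta^{-1}$ with Dirichlet conditions. The operator $K$ maps $L^8$ to $W^{1,8}$ and $C^\alpha$ to $C^{1,\alpha}$. The vorticity and pressure satisfy

$$
\partial_t\omega+u\cdot\nabla\omega=\rho^{-2}\nabla^\perp\rho\cdot\nabla p, \tag{2}
$$

$$
\operatorname{div}(\rho^{-1}\nabla p)=-\operatorname{tr}\big((\nabla u)^2\big),\qquad \rho^{-1}\partial_\nu p=-\kappa|u|^2\ \text{ on }\partial D. \tag{3}
$$

An $L^4$ function is the divergence of a field in $W^{1,4}\subset C^{1/2}$. The standard Schauder estimate for the conormal problem therefore gives

$$
\|\nabla p\|_{C^{1/2}}\le C\big(D,\inf\rho,\|\rho\|_{C^{1/2}}\big)\,\|\omega\|_{L^8}^2 . \tag{4}
$$

By a $C^{1,\alpha}$ solution we mean one with $(\rho,u)\in C^1_{t,x}\cap L^\infty_{\rm loc}([0,T);C^{1,\alpha}(\overline D))$. We recall the proof of the following standard fact.

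**Proposition 2.** *Let $0<\alpha\le1/4$. Admissible $C^{1,\alpha}$ data have a unique maximal $C^{1,\alpha}$ solution. If its lifespan $T$ is finite, then $\int_0^T\|\nabla u\|_\infty\,dt=\infty$.*

*Proof.* Consider the continuous functions $q$ on $[0,\tau]\times\overline D$ with $\sup_t\|q\|_{C^\alpha}\le2\|\omega_0\|_{C^\alpha}+1$. Given $q$, set $u=Kq$, transport $\rho_0$ by $u$, solve (3), and solve (2) with datum $\omega_0$.

By (4), the source in (2) is bounded in $C^\alpha$. For small $\tau$, depending only on the norms of the data and on $\inf\rho_0$, this map sends the set into an equicontinuous subset of itself. It is continuous in the uniform norm, by interpolation with $C^{\alpha/2}$. Schauder's theorem gives a fixed point. At the fixed point, the field
$$u(t)-u_0+\int_0^t(u\cdot\nabla u+\rho^{-1}\nabla p)\,ds$$
is curl-free, divergence-free and tangent to $\partial D$. Hence it vanishes.

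The difference $(\tilde\rho,\tilde u,\tilde p)$ of two solutions satisfies
$$(\partial_t+u_1\cdot\nabla)\tilde\rho=-\tilde u\cdot\nabla\rho_2,\qquad 
\rho_1(\partial_t+u_1\cdot\nabla)\tilde u+\nabla\tilde p=-\rho_1\tilde u\cdot\nabla u_2+\tilde\rho\,\rho_2^{-1}\nabla p_2 .$$
An $L^2$ estimate gives uniqueness, even among Lipschitz solutions.

Suppose $\int_0^T\|\nabla u\|_\infty<\infty$. Then $\nabla\rho$ is bounded, and (4) gives $\|\nabla p\|_{C^{1/2}}\le C\|\nabla u\|_\infty\|\omega\|_\infty$. By (2) and Gronwall's inequality, $\omega$ is bounded. By (4), so is $\|\nabla p\|_{C^{1/2}}$. The transport equations for $\omega$ and $\nabla\rho$ now give a linear Gronwall inequality for $\|\omega\|_{C^\alpha}+\|\nabla\rho\|_{C^\alpha}$. The solution therefore continues past $T$. ∎

## 3. The velocity near a boundary point

Place the origin at a point of $\partial D$, with $e_2=\nu(0)$. The constants in this section are uniform in the choice of this point and in $\alpha$.

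The Riemann map of $D$ is a smooth diffeomorphism of $\overline D$ onto the closed disc. Pulling back chords, we join any $y,y'\in\overline D$ by a path $\zeta:[0,1]\to\overline D$ with

$$
\zeta'=y'-y+O(|y'-y|^2),\qquad |\zeta(\tau)-y|\asymp\tau|y'-y|. \tag{5}
$$

Call a positive function $h(r)$ *slowly varying* if $|rh'|\le h/2$. For such $h$,

$$
|\nabla\Psi|\le h(|\cdot|)\quad\Longrightarrow\quad|\Psi(y)-\Psi(y')|\le Ch(|y|)\,|y-y'|\quad\text{if }|y'|\le2|y|. \tag{6}
$$

Indeed, $h(|\zeta|)\le Ch(|y|)(|y|/|\zeta|)^{1/2}$ on the path, and the last factor has bounded mean along it.

For $x\in\overline D\setminus\{0\}$ and $r=|x|$, put
$$B_x=\overline D\cap B(x,r/4),\qquad B'_x=\overline D\cap B(x,r/8).$$
On either set $B$ we use the weighted norm
$$\|q\|_{\beta,B}=\sup_B|q|+r^\beta[q]_{C^\beta(B)} .$$
It is submultiplicative and increases with $\beta$. Fix $\gamma\in(0,1/10]$. For $\alpha\le\gamma$, set
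$$N_x(q)=\inf\big\{\|q_1\|_{\gamma,B_x}+\alpha^{-1}\|q_2\|_{\alpha,B_x}:\ q=q_1+q_2\big\}.$$

The $C^\alpha$ Schauder constant for potentials on a ball or half-ball is $O(1/\alpha)$. This follows from the proofs of [14, Lemmas 4.4 and 4.10, Theorem 4.11], where the constant depends on $\alpha$ only through $\int_0^d s^{\alpha-1}ds$ and $d\int_d^\infty s^{\alpha-2}ds$.

Rescale by $r$ and flatten the boundary locally by a conformal map. Subtract the potentials of $q_1$ and $q_2$, and estimate the harmonic remainder. For $\psi$ vanishing on $\partial D$, this gives

$$
\|\nabla^2\psi\|_{\alpha,B'_x}\le C\Big(r^{-2}\sup_{B_x}|\psi|+N_x(\Delta\psi)\Big). \tag{7}
$$

If $B(x,r/4)\subset D$, the same argument gives, for a vector field $U$,

$$
\|\nabla U\|_{\alpha,B'_x}\le C\Big(r^{-1}\sup_{B_x}|U|+N_x(\operatorname{curl}U)+N_x(\operatorname{div}U)\Big). \tag{8}
$$

Fix $r_0\in(0,1)$. Let $S=\operatorname{diag}(-1,1)$ and
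$$\sigma_q(r)=-\frac2\pi\int_{D\cap\{r<|y|<r_0\}}\frac{y_1y_2}{|y|^4}\,q(y)\,dy ,$$
so that $\sigma_q(r)=0$ for $r\ge r_0$.

**Lemma 3.** *Let $q\in C^\alpha(\overline D)$ satisfy $|q(y)|\le h(|y|)$, with $h$ slowly varying. There is a constant matrix $M_q$ with $|M_q|\le Ch(1)$ such that, for every $x\ne0$,*
$$\|\nabla Kq-M_q-\sigma_q(r)S\|_{\alpha,B_x'}\le C\big(h(r)+N_x(q)\big).$$
*If $B(x,r/4)\subset D$, then for any $\Theta\in C^{1,\alpha}(B_x)$ the term $N_x(q)$ may be replaced by*
$$N_x(q-\partial_1\Theta)+N_x(\partial_2\Theta)+\|\nabla\Theta\|_{\alpha,B_x}.$$
*Here $C=C(D,r_0,\gamma)$.*

*Proof.* The Green function $\mathcal G$ of $D$ satisfies
$$|\nabla_x^k\mathcal G(x,y)|\le C|x-y|^{-k}\quad(k=1,2,3),\qquad
\nabla_x\nabla_x^\perp\mathcal G(0,y)=-\frac2\pi\frac{y_1y_2}{|y|^4}S+O(|y|^{-1}).$$
The first bound follows from the explicit formula in the disc. The second identity holds with no error term in the half-plane. It transfers to $D$ by a conformal map of the form $y+O(|y|^2)$ near $0$.

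Choose $n=n(D)\ge4$ so that the paths (5) between points of $\overline D\cap B(0,2r)$ stay in $B(0,nr/2)$. Split $q=q^{\rm in}+q^{\rm out}$, where $q^{\rm in}=q\mathbf 1_{|y|<nr}$.

The bound with $k=1$ gives $|Kq^{\rm in}|\le Crh(r)$. Hence $|\Delta^{-1}q^{\rm in}|\le Cr^2h(r)$ on $B_x$. By (7),
$$\|\nabla Kq^{\rm in}\|_{\alpha,B'_x}\le C\big(h(r)+N_x(q)\big).$$
For the variant with $\Theta$, apply (8) to $U=Kq^{\rm in}-(\Theta-\Theta(x))e_2$. Its curl is $q-\partial_1\Theta$ and its divergence is $-\partial_2\Theta$.

The bound with $k=3$ gives $|\nabla^2Kq^{\rm out}|\le Ch(r)/r$ on $\overline D\cap B(0,nr/2)$. So
$$\|\nabla Kq^{\rm out}-\nabla Kq^{\rm out}(0)\|_{\alpha,B'_x}\le Ch(r).$$
Finally, let
$$k(y)=\nabla_x\nabla_x^\perp\mathcal G(0,y)+\frac2\pi\frac{y_1y_2}{|y|^4}\mathbf 1_{|y|<r_0}S=O(|y|^{-1}),\qquad M_q=\int_Dkq .$$
Then $|M_q|\le Ch(1)$, and
$$\nabla Kq^{\rm out}(0)=\sigma_q(nr)S+M_q-\int_D kq^{\rm in}=\sigma_q(r)S+M_q+O(h(r)).\qquad∎$$

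## 4. The moving frame and the bootstrap

Take data as in Theorem 1, with lifespan $T\le\infty$. Let $z(t)\in\partial D$ be the particle that starts at $x_0$. From now on we use positively oriented Cartesian coordinates with origin $z(t)$ and $e_2=\nu(z(t))$. The domain becomes $D_t$. Particles move with a divergence-free velocity $v$ satisfying

$$
v(t,0)=0,\qquad \nabla v=\nabla K\omega+\Omega(t),\qquad|\Omega(t)|\le C\|u(t)\|_\infty, \tag{9}
$$

where the matrix $\Omega(t)$ comes from the rotation of the frame. Put
$$\theta=\frac{\rho}{\varepsilon(1+\alpha)},\qquad W=\nabla^\perp\theta,\qquad g=-\varepsilon(1+\alpha)\rho^{-2}\nabla p .$$
Equation (2) becomes $(\partial_t+v\cdot\nabla)\omega=-g\cdot W$.

Let $\Psi_{s,t}:\overline D_t\to\overline D_s$ be the flow of $v$. For a given final time $t$, write
$$\xi=\Psi_{0,t},\qquad P(s)=(\nabla\Psi_{s,0})\circ\xi,\qquad Y=W_0\circ\xi .$$
The flow preserves area, so $W(s)\circ\Psi_{s,t}=P(s)Y$. Therefore

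$$
\omega(t)=\omega_0\circ\xi+q(t),\qquad q(t)=-\int_0^t\big(g(s)\circ\Psi_{s,t}\big)\cdot P(s)Y\,ds. \tag{10}
$$

Let $V(a)=|a|^{\alpha-1}a$. Split $W_0=\overline W+W'$, where $W'$ is the contribution of $\rho'$. Then $W'(0)=0$ and $[W']_{C^\alpha}\le C\delta$. The field $\overline W-V^\perp$ is Lipschitz and vanishes at $0$. Consequently

$$
|\overline W(a)|\le C|a|^\alpha,\qquad|\overline W(a)-\overline W(a')|\le C\max(|a|,|a'|)^{\alpha-1}|a-a'|, \tag{11}
$$

and the same bounds hold for $V$.

Define the strain at scale $r$, its density in $\log r$, and the accumulated compression by
$$\sigma(r,t)=\sigma_{q(t)}(r),\qquad m=-r\partial_r\sigma,\qquad\lambda(r,t)=\exp\int_0^t\sigma(r,s)\,ds .$$
Set also
$$G=\int_0^t\lambda^{1+\alpha}ds,\qquad F=\int_0^tG\,ds,\qquad f=\frac{r^\alpha F}{\alpha},\qquad w=r^\alpha G=\alpha f_t .$$
Once $t$ and $x$ are fixed, we write $r=|x|$, $\lambda=\lambda(r,t)$, and
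$$L(s)=\operatorname{diag}\big(\lambda(r,s)^{-1},\lambda(r,s)\big),\qquad\mu=\frac{\lambda(r,t)}{\lambda(r,s)},\qquad b=(\lambda r)^\alpha,\qquad I=\int_0^t\lambda(r,s)\,ds .$$

**Bootstrap hypotheses.** Let $\eta\le1/10$, and let $t_0>0$ be the constant from Lemma 5 below. Let $t_*<T$ with $t_*\le t_0$. Assume that, for all $t\le t_*$, $x\in\overline D_t\setminus\{0\}$ and $r>0$,

$$\int_0^t\big|\nabla v(s,\Psi_{s,t}x)-\sigma(|x|,s)S\big|\,ds\le\eta, \tag{H1}$$

$$\int_0^t|m(r,s)|\,ds\le\eta,\qquad\int_0^t\max(-\sigma(r,s),0)\,ds\le\eta, \tag{H2}$$

$$\lambda^\alpha I/G\le3. \tag{H3}$$

The suprema over $x$ and $r$ of the left sides are continuous in $t$. To see this, note that $q(t)\in C^\alpha$ and $q(t,0)=0$. Thus $\sigma$, $m$ and $\nabla v$ are bounded on compact subintervals of $[0,T)$, and so is the derivative of $\log|x|$ along trajectories. The left sides are therefore equicontinuous in $t$, if (H1) is written in terms of the particle label. As $t\to0$ they tend uniformly to $0,0,0,1$.

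We will improve $\eta$ to $\eta/2$ and $3$ to $2$, and show that $t_*\le C\sqrt\alpha$.

**Order of constants.** In Section 5, constants depend only on $D,\bar\rho,\bar u,x_0,\varepsilon$. There we fix $\eta$ and $r_0$, and in Section 6 we fix $\gamma$. Later constants may depend on these three numbers. No constant depends on $\alpha$, $\delta$ or $t_*$. The numbers $\alpha_0$ and $\delta$ are chosen last.

## 5. Consequences of the hypotheses

By (H2),

$$
|r\partial_r\log\mu|\le\eta,\qquad e^{-\eta}\le\mu\le Cr^{-1/10}\qquad(r\le\operatorname{diam}D). \tag{12}
$$

The case $s=0$ gives the same bounds for $\lambda$. By (H2) and (H3), $bI\asymp w$.

**Lemma 4.** *Let $0\le s'\le s\le t\le t_*$.*

*(a) At the point $x$, $\ |P(s)P(s')^{-1}-L(s)L(s')^{-1}|\le C\eta\,\lambda(r,s)/\lambda(r,s')$.*

*(b) On $B_x$, the map $\Psi_{s,t}$ is $C\mu$-Lipschitz, and $cr/\mu\le|\Psi_{s,t}|\le C\mu r$.*

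*(c) $|\xi(x)-(\lambda x_1,\lambda^{-1}x_2)|\le C(\eta+r)\lambda r$.*

*Proof.* (a) As a function of $s$, the matrix $\frac{\lambda(r,s')}{\lambda(r,s)}P(s)P(s')^{-1}$ solves a linear equation with coefficient $\operatorname{diag}(-2\sigma,0)+E$. By (H1), $\int|E|\,ds\le\eta$. By (H2), the propagators of the diagonal part have norm at most $e^{2\eta}$. Duhamel's formula and Gronwall's inequality give (a).

(b) On $2\times2$ matrices of determinant one, inversion agrees with a linear isometry. Hence (a) also holds for the inverse matrices. In particular, $\nabla\Psi_{s,t}=P(s)P(t)^{-1}$ and its inverse both have norm at most $C\mu$. Now (6) and (12) give the Lipschitz bound and the upper bound.

For the lower bound, regard $|x|/\mu(|x|)$ as a function of $\Psi_{s,t}x$. It vanishes at $0$ and has bounded gradient. So it is at most $C|\Psi_{s,t}x|$.

(c) Integrate $\nabla\xi$ along the path (5) from $0$ to $x$. With $\lambda_\tau=\lambda(|\zeta(\tau)|,t)$, we have
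$$\nabla\xi=\operatorname{diag}(\lambda_\tau,\lambda_\tau^{-1})+O(\eta\lambda_\tau),\qquad(\lambda_\tau/\lambda)^{\pm1}\le(C/\tau)^\eta .$$
Since $\int_0^1\big((C/\tau)^\eta-1\big)d\tau\le C\eta$, (c) follows. ∎

**Lemma 5 (effective gravity).** *If $t_0$ is small enough, then for $t\le t_*$,*
$$\|u(t)\|_\infty+\|g(t)\|_{C^{1/2}}\le C,\qquad g_2(t,0)\ge c>0 .$$

*Proof.* By Lemma 4(a) and (12), $|W|\le Cr^{-1/10}$. So $\rho$ is bounded in $W^{1,8}\subset C^{1/2}$. It is bounded below because it is transported. By (2) and (4),
$$\|\omega(t)\|_{L^8}\le C+C\int_0^t\|\omega\|_{L^8}^2\,ds .$$
For small $t_0$ this bounds $\|\omega\|_{L^8}$, and hence $\|u\|_\infty$ and $\|g\|_{C^{1/2}}$.

In the original frame, $\dot z=u$ and $\ddot z=-\nabla p/\rho$ are therefore bounded. After decreasing $t_0$, both $\kappa(z(t))$ and $|\dot z(t)|$ stay bounded below by a positive constant. The boundary condition in (3) gives
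$$g_2(t,0)=\varepsilon(1+\alpha)\,\kappa(z(t))\,|\dot z(t)|^2/\rho_0(x_0)\ge c.\qquad∎$$

Put $\Gamma=\int_0^tL(s)g(s,0)\,ds$. By Lemma 5, $|\Gamma|\le CI$ and $\Gamma_2\asymp I$.

**Lemma 6.** *If $\eta$ and $r_0$ are small enough and $\delta\le\eta$, then the following hold.*

*(a) $|q|\le Cw$ and $|W|\le C\lambda b$.*

*(b) For $r<r_0$, $\ m\asymp w$ and $\sup_{|x|=r}|W|\asymp\lambda b$.*

*(c) If $B(x,r/4)\not\subset D_t$, then $|\xi|\ge c\lambda r$ on $B_x$.*

*Proof.* By Lemma 4(b), $|Y|\le Cb$. Together with (10) and Lemma 4(a), this gives (a).

For (b), write $x=r(\cos\vartheta,\sin\vartheta)$ and $a^0=(\lambda x_1,\lambda^{-1}x_2)$. Then $\lambda r|\cos\vartheta|\le|a^0|\le C\lambda r$. Lemmas 4 and 5, with (11) and (12), give
$$P(s)=L(s)+O(\eta\lambda(r,s)),\qquad g(s,\Psi_{s,t}x)=g(s,0)+O(r^{1/4}),$$
$$|\cos\vartheta|\,\big|Y-V(a^0)^\perp\big|\le C(\eta+\delta+r^{1/4})\,b .$$
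Inserting these in (10), we get
$$-q\cos\vartheta=\big(\Gamma_2V_1(a^0)-\Gamma_1V_2(a^0)\big)\cos\vartheta+O\big((\eta+r^{1/4})bI\big).$$

Now $m=-\frac2\pi\int q\cos\vartheta\sin\vartheta\,d\vartheta$. The integral is over an arc that differs from $(0,\pi)$ by a set of measure $O(r)$. On $(0,\pi)$ the term with $\Gamma_1$ integrates to zero, because $V_2(a^0)$ is even under $\vartheta\mapsto\pi-\vartheta$. For the other term,
$$V_1(a^0)\cos\vartheta=\lambda r|a^0|^{\alpha-1}\cos^2\vartheta\ge cb\cos^2\vartheta .$$
Hence $m\ge\big(c-C(\eta+r_0^{1/4})\big)bI$. The same approximations at $\vartheta=\pi/4$ give $W_2\ge\big(c-C(\eta+r_0^{1/4})\big)\lambda b$. With (a), this proves (b).

For (c), first let $r\ge r_0$. Then $\lambda=1$ and Lemma 4(b) applies. If $r<r_0$, the ball meets the boundary, so $|x_2|\le r/4+Cr^2\le r/3$. Then $|y_1|\ge r/2$ for all $y\in B_x$, and Lemma 4(c) gives $|\xi_1(y)|\ge c\lambda r$. ∎

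We now fix $\eta$ and $r_0$.

## 6. A Riccati inequality in the scale variable

By Lemma 6, $m\ge0$ and $\sigma\ge0$. So $\lambda\ge1$, and $\lambda$ is nondecreasing in $t$.

**Lemma 7.** *For $0<t\le t_*$ and $r\le\operatorname{diam}D$,*

$$
f\le C,\qquad t\le C\sqrt\alpha,\qquad|r\partial_r\log\lambda|+|r\partial_r\log w|+|r\partial_r\log f|\le C\alpha . \tag{13}
$$

*Moreover, there is a constant $\gamma\in(0,1/10]$ such that*

$$
f_t/f=G/F\ge2/t+8\gamma\sigma . \tag{14}
$$

*Proof.* Let $r<r_0$. Put $\mathcal D=-r\partial_r$, $\Lambda=\lambda^{1+\alpha}=F_{tt}$ and $H=\mathcal D\log\Lambda$. By Lemma 6,
$$H_t=(1+\alpha)m\asymp r^\alpha G,\qquad H\asymp r^\alpha F=\alpha f .$$
Since $\Lambda$ is nondecreasing in time,

$$
G^2=2\int_0^tG\Lambda\,ds\le2F\Lambda . \tag{15}
$$

Thus $(F^2)_{tt}\le6F\Lambda$, while $(\mathcal DF)_{tt}=H\Lambda\ge cr^\alpha F\Lambda$. Integrating twice in time gives
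$$\mathcal DF\ge cr^\alpha F^2,\qquad\text{that is,}\qquad\partial_r(1/F)\ge cr^{\alpha-1}.$$
Integrate over $(r',r)$ and let $r'\to0$. This gives $1/F\ge cr^\alpha/\alpha$, so $f\le C$ for $r\le r_0$.

For $r\ge r_0$ we have $F=t^2/2$. Taking $r=r_0$ gives $t^2\le C\alpha$, and then $f\le C$ up to $r=\operatorname{diam}D$. Since $H$ is nondecreasing in time, $\mathcal D\log G$ and $\mathcal D\log F$ lie in $[0,H]$. As $H\le C\alpha$, (13) follows.

To prove (14), use Fubini's theorem to write
$$\mathcal DG(t)=\int_0^tH_t(s)\big(G(t)-G(s)\big)ds,\qquad 
\mathcal DF(t)=\int_0^tH_t(s)\big(F(t)-F(s)-(t-s)G(s)\big)ds .$$
Therefore
$$\mathcal D\log\frac GF=\int_0^tH_t(s)\,k(s)\,ds,\qquad k(s)=\frac{F(s)+(t-s)G(s)}{F(t)}-\frac{G(s)}{G(t)} .$$
Multiplying $F(t)\le F(s)+(t-s)G(t)$ by $G(s)/G(t)\le1$ shows that $k\ge0$.

Let $J(t)=\int_0^tG^2ds$. Then $J^2=2\int_0^t JG^2ds\le2G^2\int_0^tJ\,ds$. By (15), $(FG)_t\ge\frac32G^2$, so $J\le\frac23FG$. Hence
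$$\int_0^tGk\,ds=\frac F2+\frac1F\int_0^tJ\,ds-\frac JG\ \ge\ \frac{(F-J/G)^2}{2F}\ \ge\ \frac F{18}.$$
It follows that $\mathcal D(G/F)\ge cr^\alpha G\ge8\gamma m=8\gamma\,\mathcal D\sigma$ for a suitable $\gamma$. For $r\ge r_0$ we have $G/F=2/t$ and $\sigma=0$. Integrating inward from $r_0$ proves (14). ∎

From now on $\alpha\ll\gamma$. By (14) and (15), $G_t/G\ge1/t+4\gamma\sigma$. Integrate this and (14) in time, and use $G/t\to1$ as $t\to0$. For $0<s\le t$ we obtain

$$
\mu^{8\gamma}\le\frac{f(r,t)}{f(r,s)},\qquad\mu^{4\gamma}\le\frac{G(r,t)}{G(r,s)},\qquad I\ge\lambda^{-\alpha}G\ge t\lambda^{2\gamma}. \tag{16}
$$

This improves (H3):
$$\lambda^\alpha I=\int_0^t\mu^\alpha\,dG(s)\le\int_0^t\Big(\frac{G(t)}{G(s)}\Big)^{\alpha/(4\gamma)}dG(s)=\frac{G(t)}{1-\alpha/(4\gamma)}\le2G(t).$$
Hypothesis (H2) is improved too, since $\sigma\ge0$ and $\int_0^t|m|\,ds\le C\alpha\le\eta/2$. It remains to improve (H1).

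## 7. The weighted Hölder estimate

For fixed $t$ and $x$, define on $B_x$
$$E(s)=(\nabla v)(s)\circ\Psi_{s,t}-\sigma(r,s)S,\qquad\mathcal E(t,x)=\int_0^t\|E(s)\|_{\alpha,B_x}\,ds .$$
The quantity $\mathcal E$ dominates the left side of (H1). Its supremum over $t\le t_*$ and $x$ is finite, because $t_*<T$.

**Lemma 8.** *There are matrices $M(t)$ with $|M(t)|\le C$ such that, for all $x\neq0$,*

$$
\|\nabla v(t)-M(t)-\sigma(r,t)S\|_{\alpha,B'_x}\le Cr^{\alpha/2}+C\big(\alpha+\delta+\mathcal E(t,x)\big)f_t(r,t). \tag{17}
$$

*Proof.* Norms are taken on $B_x$ unless stated otherwise.

*Step 1: the deformation.* For $y\in B_x$, let $\Pi_y(s,s')=P(s,y)P(s',y)^{-1}$. By Lemma 4(a) and (12), $|\Pi_y(s,s')|\le C\lambda(r,s)/\lambda(r,s')$. Duhamel's formula gives
$$P(s,y)-L(s)=\int_0^s\Pi_y(s,s')E(s',y)L(s')\,ds',$$
$$P(s,y)-P(s,y')=\int_0^s\Pi_y(s,s')\big(E(s',y)-E(s',y')\big)P(s',y')\,ds' .$$
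Hence

$$
\|P(s)-L(s)\|_\alpha\le C\mathcal E\,\lambda(r,s). \tag{18}
$$

*Step 2: the transported datum.* Write $Y=\overline Y+Y'$, where $\overline Y=\overline W\circ\xi$ and $Y'=W'\circ\xi$. By (11) and Lemma 4(b),
$$\|\overline Y\|_\alpha\le Cb,\qquad\|Y'\|_\alpha\le C\delta b,\qquad
|\overline Y(y)-\overline Y(y')|\le Cb\min\Big(1,\frac{\lambda|y-y'|}{\inf_{B_x}|\xi|}\Big).$$
The last bound uses that $\overline W$ is rough at only one point. It gives

$$
\|\overline Y\|_\gamma\le Cb\Big(\frac{\lambda r}{\inf_{B_x}|\xi|}\Big)^\gamma\le Cb\lambda^{2\gamma}. \tag{19}
$$

*Step 3: the generated vorticity.* Call a function *controlled* if its $N_x$ norm is at most $C(\alpha+\delta+\mathcal E)f_t$. Since $w=\alpha f_t$, a function is controlled if its $\gamma$-norm is $O(w)$, or if its $\alpha$-norm is $O((\delta+\mathcal E)w)$.

Let $\tilde g(s)=g(s)\circ\Psi_{s,t}-g(s,0)$. By Lemmas 4 and 5, $\|\tilde g(s)\|_{1/2}\le C(\lambda r)^{1/2}$. By (12), this is at most $C\lambda^{-2\gamma}$. By (16), $|\Gamma_1|\le Ct\le C\lambda^{-2\gamma}I$. Formula (10) reads
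$$q+\Gamma_2Y_2=-\Gamma_1Y_1-\int_0^t\tilde g\cdot LY\,ds-\int_0^t(g\circ\Psi_{s,t})\cdot(P-L)Y\,ds .$$
In the first two terms on the right, the part containing $\overline Y$ has $\gamma$-norm $O(w)$, by (19). The part containing $Y'$ has $\alpha$-norm $O(\delta w)$. The third term has $\alpha$-norm $O(\mathcal Ew)$, by (18). So $q+\Gamma_2Y_2$ is controlled. There are now two cases.

Suppose $B(x,r/4)\not\subset D_t$. Lemma 6(c) and (19) give $\|\overline Y\|_\gamma\le Cb$. Then $\Gamma_2Y_2$ is controlled, and so is $q$.

Suppose $B(x,r/4)\subset D_t$. Take $\Theta=-(\Gamma_2/\lambda)\,\theta(t)$, where $\Gamma_2/\lambda$ is a constant on $B_x$. Since $\nabla^\perp\theta=P(t)Y$, (18) gives
$$\partial_1\Theta=-\Gamma_2Y_2+O(\mathcal Ew),\qquad\partial_2\Theta=\Gamma_2\lambda^{-2}Y_1+O(\mathcal Ew),$$
with the errors measured in the $\alpha$-norm. Thus $q-\partial_1\Theta$ is controlled. By (19), so is $\partial_2\Theta$. Also $\|\nabla\Theta\|_\alpha\le C(1+\mathcal E)w$.

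In both cases we apply Lemma 3 with $h=Cw$, which is slowly varying by (13). It gives $|M_q|\le C$ and
$$\|\nabla Kq-M_q-\sigma(r,t)S\|_{\alpha,B'_x}\le C(\alpha+\delta+\mathcal E)f_t .$$

*Step 4: the initial vorticity.* Write $\omega_0\circ\xi=\omega_0(0)+\bar q+q'$. Here $\bar q$ and $q'$ come from $\bar u$ and $u'$, and both vanish at $0$. By Lemma 4(b) and (12),
$$\|\bar q\|_\gamma\le C\lambda r\le Cr^{1/2},\qquad\|q'\|_\alpha\le C\alpha b\le C\alpha r^{\alpha/2}.$$
Apply Lemma 3 to $\bar q$ with $h=Cr^{1/2}$, and to $q'$ with $h=C\alpha r^{\alpha/2}$. The functions $\sigma_{\bar q}$ and $\sigma_{q'}$ are bounded. They differ from their limits at $r=0$ by at most $C\int_0^rh(r')\,dr'/r'\le Cr^{\alpha/2}$. The field $K1$ is smooth.

So $\nabla K(\omega_0\circ\xi)$ equals a bounded constant matrix plus $O(r^{\alpha/2})$ in the norm $\|\cdot\|_{\alpha,B_x'}$. With (9), this proves (17). ∎

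**Lemma 9.** *For small $\alpha$, $\ \mathcal E(t,x)\le C(\sqrt\alpha+\delta)$.*

*Proof.* Let $A\ge1$ be a constant to be chosen, and assume $\alpha A\le1$. Until $A$ is chosen, constants do not depend on it. Put
$$Z=\sup_{t\le t_*,\ x\ne0}e^{-Af(|x|,t)}\,\mathcal E(t,x)<\infty .$$
The right side of (17) is then at most $Ce(r,t)$, where
$$e=r^{\alpha/2}+(\alpha+\delta+Ze^{Af})f_t .$$

Fix $t$, $x$ and $0<s\le t$. Let $y,y'\in B_x$, and put $\zeta=\Psi_{s,t}y$ and $\zeta'=\Psi_{s,t}y'$. By Lemma 4(b), $|\zeta|$ and $|\zeta'|$ lie in $\mathcal R=[cr/\mu,C\mu r]$, and
$$|\zeta-\zeta'|/|\zeta|\le C\mu^2|y-y'|/r .$$
If $\zeta'\in B'_\zeta$, use the Hölder part of (17) at time $s$. Otherwise use its supremum part at both points, together with $1\le(8|\zeta-\zeta'|/|\zeta|)^\alpha$. The matrix $M(s)$ cancels in differences. We obtain

$$
\|E(s)\|_{\alpha,B_x}\le C+C\mu^{2\alpha}\sup_{r'\in\mathcal R}\Big(e(r',s)+|\sigma(r',s)-\sigma(r,s)|\Big). \tag{20}
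$$

Let $j(s)=\sqrt{f(r,s)f(r,t)}$. This function increases from $0$ to $f(r,t)$. By (16),
$$\mu^{4\gamma}f(r,s)\le j(s),\qquad\mu^{4\gamma}f_t(r,s)\le2j'(s).$$
Let $r'\in\mathcal R$. Using (12), (13), $0\le m\le C\alpha f_t$ and $\alpha\ll\gamma$, we get
$$
\begin{aligned}
f(r',s)&\le(C\mu)^{C\alpha}f(r,s)\le j(s)+C\alpha,\\
\mu^{2\alpha}f_t(r',s)&\le(C\mu)^{C\alpha}f_t(r,s)\le Cj'(s),\\
\mu^{2\alpha}|\sigma(r',s)-\sigma(r,s)|&\le C\alpha\,(C\mu)^{C\alpha}\log(C\mu)\,f_t(r,s)\le C\alpha j'(s),\\
\mu^{2\alpha}(r')^{\alpha/2}&\le C(\mu^5r)^{\alpha/2}\le C .
\end{aligned}
$$
Since $\alpha A\le1$, (20) becomes
$$\|E(s)\|_{\alpha,B_x}\le C+C\big(\alpha+\delta+Ze^{Aj(s)}\big)j'(s).$$
Integrate in $s$, and use $t\le C\sqrt\alpha$ and $f\le C$:
$$\mathcal E(t,x)\le C(\sqrt\alpha+\delta)+\frac{C_*}{A}\,Z\,e^{Af(r,t)} .$$
Choose $A=\max(1,2C_*)$. Then $Z\le C(\sqrt\alpha+\delta)$. Since $f\le C$, the lemma follows. ∎

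## 8. Proof of Theorem 1

**Finite lifespan.** Choose $\delta$ and $\alpha_0$ so small that all the preceding smallness conditions hold, that Lemma 9 gives $\mathcal E\le\eta/2$, and that (13) gives $t_*\le t_0/2$. Every bootstrap hypothesis is then strictly improved. By continuity, the hypotheses hold for all $t_*<\min(T,t_0)$. Since each such $t_*$ is at most $C\sqrt\alpha\le t_0/2$, we conclude that
$$T\le C\sqrt\alpha .$$
All the estimates above hold on $[0,T)$.

**Rates.** Let $\Phi(t)=\sup_{r\le r_0}f_{tt}(r,t)$ and $\sigma_0(t)=\sigma(0+,t)$. By (13) and (15), $f_t\le C\sqrt\Phi$ for $r\le r_0$. The bound extends to $r\le\operatorname{diam}D$, since $f_t=r^\alpha t/\alpha$ for $r\ge r_0$.

We claim that $\sigma_0\le C\sqrt\Phi$. Recall that $0\le\mathcal D\log G\le C\alpha f$. So there is $c_1>0$ such that $r\partial_r\log w\ge\alpha/2$ wherever $f\le c_1$. Let $r_1\in(0,r_0]$ be maximal with $f(\cdot,t)\le c_1$ on $(0,r_1]$. It exists because $f\to0$ as $r\to0$ for each $t<T$. Then
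$$\sigma_0-\sigma(r_1,t)\le C\int_0^{r_1}w\,\frac{dr}r\le\frac{C}{\alpha}\,w(r_1,t)=Cf_t(r_1,t).$$
If $r_1=r_0$, then $\sigma(r_1,t)=0$. Otherwise $f(r_1,t)=c_1$, and (14) gives $\sigma(r_1,t)\le Cf_t(r_1,t)$. This proves the claim.

By (17), $\|\nabla u\|_\infty\le C(1+\sqrt\Phi)$. So $\Phi$ is unbounded, by Proposition 2. Since $\partial_t\log f_{tt}=(1+\alpha)\sigma$, the function $\Phi$ is locally Lipschitz and satisfies $0\le\Phi'\le C\Phi^{3/2}$. Hence $\Phi(t)\ge c(T-t)^{-2}$. As $\Phi(0)\le1/\alpha$, this gives $T\ge c\sqrt\alpha$.

In the other direction, $f\le C$ up to time $T$, while $f_t$ and $f_{tt}$ are nonnegative and nondecreasing in time. Taylor's formula gives
$$f_t\le C(T-t)^{-1},\qquad f_{tt}\le C(T-t)^{-2}.$$
For $t\ge T/2$, monotonicity also gives
$$\sup_{r\le r_0}f_t(r,t)\ge(T-t)\,\Phi(2t-T)\ge c(T-t)^{-1}.$$

Now $\lambda b=\alpha f_{tt}$, $w=\alpha f_t$ and $m\le C\|q\|_\infty$. Lemma 6 therefore yields
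$$\|\nabla\rho(t)\|_\infty\asymp\alpha(T-t)^{-2},\qquad\|q(t)\|_\infty\asymp\alpha(T-t)^{-1}\qquad(T/2\le t<T).$$
Since $\|\omega-q\|_\infty=\|\omega_0\|_\infty$, the vorticity has the stated rate for $t$ close to $T$.

**Location.** Fix $\ell>0$. For $r\ge\ell$, (12) bounds $\lambda$ up to time $T$, and hence also $w$, $f_t$ and $\sigma$. By (17), $\nabla u$ is bounded in $C^\alpha$ at distance at least $\ell$ from $z(t)$. By (18) and $W=P(t)Y$, so is $\nabla\rho$. Finally, $|\dot z|\le C$, so $z(t)$ converges to a point $z_*\in\partial D$. ∎

**Remark (Boussinesq).** Replace the momentum equation by $\partial_tu+u\cdot\nabla u+\nabla p=-\rho\mathbf e$, with $\mathbf e$ a constant vector. Then (10) holds with $g=\varepsilon(1+\alpha)\mathbf e$. Proposition 2 and Lemma 5 hold by the same arguments, without the pressure estimate, provided $\mathbf e\cdot\nu(x_0)>0$. The rest of the proof is unchanged. So Theorem 1 also holds for the Boussinesq system, with $\mathbf e\cdot\nu(x_0)>0$ in place of the conditions on $\kappa(x_0)$ and $\bar u(x_0)$. This gives the boundary blow-up of [6, 7] in general domains and without symmetry.
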